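\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{A Szemer\'edi--Trotter theorem for the buildings of simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Points and lines in the plane, and directed points and tangent circles, are the two
smallest members of an infinite list of incidence geometries, the spherical buildings of
the simple real Lie groups. We prove one incidence bound for the entire list. It depends
only on the Coxeter diagram, it needs no non-degeneracy assumption, and in every one of
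these geometries it is attained, up to a subpolynomial factor, by a lattice configuration.

We first work out two instances by elementary means. The first concerns tangencies between
$m$ directed points and $n$ spheres in $\R^d$. For $d=2$ we obtain the bound
$O^*(m^{5/4}+n^{10/9})$, which is tight when its two terms are equal. For $m=n$ we obtain
$O(n^{1.172})$, with a constant independent of $d$; the bound of Sharir, Solomon and
Zlydenko, for the plane, is $O(n^{6/5})$. The second instance concerns complete flags in
projective space.

We then treat all the buildings, of any rank. For example, $n$ points and $n$ lines of the
generalized $g$-gon of a Lie group have $O^*(n^{\sec^2(\pi/2g)})$ incidences. For $g=3$
this is the Szemer\'edi--Trotter exponent.

The proofs use no space decomposition and no auxiliary polynomial. We reveal a random flag
through a long sequence of noisy measurements of a moment map, and use the group to
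recenter the configuration before each measurement.
\end{abstract}

\section{Introduction}

\subparagraph*{Our results: An overview.}
An incidence between a point and a line is a \emph{flag}. The Szemer\'edi--Trotter theorem
says that a set of flags cannot have too few points and too few lines at the same time.
The question makes sense for the flags of any simple Lie group, and in this paper we answer
it for all such groups at once, for one ratio of the parameters in each group sharply.
We treat directed points and spheres in Section~\ref{sec:spheres}, flags in projective
space in Section~\ref{sec:flags}, and the general case in Section~\ref{sec:general}.
Only the last of these requires any Lie theory.

All logarithms are natural. The notation $O^*(\cdot)$ hides a factor $e^{O(\sqrt{\log N})}$,
where $N\ge2$ is the total number of objects in the configuration.

\subparagraph*{Incidence problems.}
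The model for our results is the following theorem.

\begin{theorem}[Szemer\'edi and Trotter \cite{ST}]
The number of incidences between $m$ points and $n$ lines in $\R^2$ is
$O(m^{2/3}n^{2/3}+m+n)$.
\end{theorem}

It was extended to the complex plane by T\'oth \cite{Toth} and, with an $\varepsilon$ in the
exponent, to the quaternionic plane by Solymosi and Tao \cite{SolTao}. Lewko \cite{Lewko}
and Miao and Xie \cite{MX} have recently found algebraic proofs.

A \emph{directed point} in $\R^d$ is a pair $(p,\pm u)$, where $p$ is a point and $u$ is a
unit vector. It is \emph{tangent} to a sphere that passes through $p$ and is normal to $u$
there. A unit circle in $\R^3$ is \emph{anchored} if it passes through the origin.
Building on Ellenberg, Solymosi and Zahl \cite{ESZ} and on Guth and Katz \cite{GK},
Sharir, Solomon and Zlydenko proved the following.

\begin{theorem}[Sharir, Solomon and Zlydenko \cite{SSZ}]\label{thm:ssz}
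The number of tangencies between $m$ directed points and $n$ circles in the plane is
$O(m^{3/5}n^{3/5}+m+n)$. So is the number of incidences between $m$ points and $n$
anchored unit circles in $\R^3$.
\end{theorem}

They asked whether this bound is tight, and expected that it is not. For related work see
Zahl \cite{Zahl} on tangent spheres in $\R^3$, and \cite{Cut} on cutting circles into
pseudo-segments.

\subparagraph*{Generalized polygons and buildings.}
A \emph{generalized $g$-gon} is a point-line geometry whose incidence graph has diameter
$g$ and girth $2g$. A projective plane is a generalized triangle, and both problems in
Theorem~\ref{thm:ssz} take place in the generalized quadrangle of the group $O(2,3)$. The
girth alone implies that $n$ points and $n$ lines have $O(n^{1+1/(g-1)})$ incidences. For
$g=3,4,6$ this is tight over finite fields.

In higher rank, a simple real Lie group of real rank $\ell$ has a \emph{spherical building}.
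Its complete flags are called \emph{chambers}, and each of them has $\ell$ members. An
\emph{$i$-panel} is a class of chambers that agree in all members but the $i$-th.
The Weyl group is generated by the reflections in the walls of a simplicial cone in $\R^\ell$,
and we denote the inner unit normals of these walls by $u_1,\ldots,u_\ell$. For $\ell=2$ the
cone has angle $\pi/g$, the chambers are the incident pairs of a generalized $g$-gon, and the
panels correspond to its points and its lines.

\subparagraph*{Our results.}
Our main result is the following; see Theorems~\ref{thm:main} and~\ref{thm:tight} for the
full statements.

\begin{theorem}\label{thm:intro}
Let $E$ be a finite set of chambers in the building of a noncompact simple real Lie group,
and let $n_i$ be the number of $i$-panels that it meets. For every unit vector $\xi$ in the
cone there is an index $i$ such that
\[
|E|^{\,1-\ip{\xi}{u_i}^2}=O^*(n_i).
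\]
The implied constant depends only on the Weyl group. When $\xi$ points along the sum of the
positive roots, counted with multiplicity, there are arbitrarily large sets $E$ with
$n_i=O(|E|^{1-\ip{\xi}{u_i}^2})$ for all $i$.
\end{theorem}

For $n$ points and $n$ lines in a generalized triangle, quadrangle or hexagon, this lowers
the combinatorial exponents $3/2$, $4/3$ and $6/5$ to
\[
4/3,\qquad 4-2\sqrt2<1.172,\qquad 8-4\sqrt3<1.072 .
\]
In particular, neither part of Theorem~\ref{thm:ssz} is tight. For $N^8$ directed points and
$N^9$ circles, Theorem~\ref{thm:ssz} gives $O(N^{10.2})$ tangencies, and we show that the
truth is $N^{10+o(1)}$. Theorem~\ref{thm:intro} gives matching upper and lower exponents in
the same way for the octonionic plane, the hexagons of type $G_2$, the polar spaces of every
rank and dimension, and the exceptional geometries up to $E_8$.

We stress one limitation. Our upper bounds hold for all values of the $n_i$, but in each
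building we prove tightness only for one ratio $\log n_1:\cdots:\log n_\ell$.
We return to this in Section~\ref{sec:conclusion}.

\subparagraph*{Balanced position and noisy measurements.}
The proof combines two known ideas. The first is to move a weighted configuration to a
position in which its moment map has mean zero. This is the theorem of Kempf and Ness
\cite{KN}. In projective space it is the isotropic position of Barthe \cite{Barthe} and
Forster \cite{Forster}, which has been applied to collinearity problems in \cite{DSW,KL}.
In symmetric spaces it was developed by Kapovich, Leeb and Millson \cite{KLM}. The second
idea is Eldan's stochastic localization \cite{Eldan}, in which a measure is tilted
repeatedly by small random linear functions. We also use the moment estimate behind Arimoto's
converse to the coding theorem \cite{Arimoto}.

What links these ideas to incidences is that the moment map of a flag makes a fixed angle
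with the moment map of each of its panels, in every position of the configuration. Hence
each measurement reveals the flag \emph{within its $i$-panel} at only a fixed fraction of the
rate at which it reveals the flag itself. If the panels are large, the process runs for a
long time, and so there must have been many flags to begin with.

\section{Directed points and spheres}\label{sec:spheres}

\subparagraph*{The setup.}
Equip $\R^{d+3}$, $d\ge2$, with a quadratic form $Q$ of signature $(2,d+1)$. A \emph{null
line} or \emph{null plane} is a linear subspace of dimension one or two on which $Q$
vanishes. There are no null subspaces of dimension three. A null line and a null plane are
incident if the plane contains the line.

\begin{theorem}\label{thm:spheres}
For every $0\le s\le1$, the number of incidences between $m$ null planes and $n$ null lines is
\[
O^*\Bigl(m^{1+s^2}+n^{1+\left(\frac{1-s}{1+s}\right)^2}\Bigr),
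\]
with an absolute implied constant. The same bound holds for tangencies between $m$ directed
points and $n$ spheres in $\R^d$, and for incidences between $m$ anchored unit circles and
$n$ points in $\R^3$.
\end{theorem}

The choice $s=1/2$ gives $O^*(m^{5/4}+n^{10/9})$, and the choice $s=\sqrt2-1$ gives
$O^*((m+n)^{4-2\sqrt2})$. We will see in Section~\ref{sec:tight} that the bound for spheres
is tight when $s\in\{1/2,1/3,\ldots,1/d\}$ and its two terms are equal.

The last two claims of the theorem follow from the first. For spheres we use Lie's model
\cite{Cecil}. Let $Q(x_0,x,y,z)=x_0z+y^2-|x|^2$, where $x\in\R^d$, and put
\[
v(c,r)=(1,\,c,\,r,\,|c|^2-r^2).
\]
A sphere with center $c$ and radius $R$ gives the two null lines spanned by $v(c,\pm R)$. For
each directed point fix a sign of $u$. The vector $v(p+ru,r)$ is an affine function of $r$, so
these vectors span a null plane, from which $(p,u)$ can be recovered. A sphere tangent to the
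directed point has center $p\pm Ru$, so one of its two lines lies in this plane.

For anchored circles, discard the at most $m$ incidences at the origin. A suitable inversion
maps each circle to a line $\{a+tu\}$, where $a,u\in\R^3$ are orthonormal. Use the form
$y_0^2+y_1^2-|x|^2$ on $\R^2\times\R^3$. Map the line to the null plane spanned by the
vectors $(1,t,a+tu)$, and map a point $x$ with $|x|\ge1$ to the null lines spanned by
$(1,\pm\sqrt{|x|^2-1},x)$. Again, distinct incidences yield distinct incidences.

\subsection{Proof of Theorem~\ref{thm:spheres}}

We begin with the counting lemma that is used throughout the paper. Let $E$ be a nonempty
finite set with partitions $\Pi_1,\ldots,\Pi_\ell$, and let $0<\tau<1$. For nonnegative
weights $w$ on $E$ put
\[
\Gamma(w)=\sum_{i=1}^{\ell}\ \sum_{\sigma\in\Pi_i}\ \max_{e\in\sigma}w(e).
\]
A probability measure $\nu$ on $E$ is \emph{spread} if $\Gamma(\nu)\le\tau$. A set
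$B_1\cup\cdots\cup B_\ell$ is \emph{thin} if each $B_i$ has at most one element in each class
of $\Pi_i$. A spread measure gives mass at most $\tau$ to every thin set.

We say that $E$ \emph{can be balanced with costs} $c_1,\ldots,c_\ell\in[0,1]$ if there is a
dimension $D$ such that, for every spread measure $\nu$, there are maps
$F,F_1,\ldots,F_\ell:E\to\R^D$ with the following properties.
\begin{enumerate}
\item[(i)] $\sum_e\nu(e)F(e)=0$, and $|F(e)|=1$ for all $e$.
\item[(ii)] $F_i$ is constant on each class of $\Pi_i$, and $|F(e)-F_i(e)|^2=c_i$ for all $e$.
\end{enumerate}
This property is inherited by subsets of $E$, with the induced partitions.

\begin{lemma}\label{lem:count}
Suppose that $E$ can be balanced with costs $c_1,\ldots,c_\ell$, and put
$A=\sqrt{\log(20\ell/\tau)}$.
\begin{enumerate}
\item[(a)] Let $t>0$. If, for each $i$, every class of $\Pi_i$ has at least
$\exp\bigl((\sqrt{c_it}+A)^2\bigr)$ elements, then $|E|\ge0.9\,e^t$.
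\item[(b)] With no assumption on the classes, there is an $i$ such that
\[
|E|^{1-c_i}\le 2\ell\,e^{A^2+2A\sqrt{\log(2|E|)}}\;|\Pi_i| .
\]
\end{enumerate}
\end{lemma}

We prove the lemma in Section~\ref{sec:lemma}, and first deduce the theorem from it.
Let $E$ be the set of incident pairs $(v,T)$, where $v$ is a null line and $T$ is a null
plane. Let $\Pi_1$ group the pairs by $T$, and let $\Pi_2$ group them by $v$.
Take $\tau=1/3$. In the next lemma, orthogonality is with respect to $Q$.

\begin{lemma}\label{lem:thin}
Fix a null line $z$ and a null plane $Z\supset z$. The pairs $(v,T)\in E$ such that
$v\perp z$ or $T\cap Z^\perp\ne0$ form a thin set.
\end{lemma}

\begin{proof}
Every such pair is of one of four kinds.

(1) $v=z$.

(2) $v\perp z$ and $z\not\subset T$. Then $T\not\subset z^\perp$, since otherwise $T+z$ would
be a null subspace of dimension three. So $v=T\cap z^\perp$.

(3) $v\perp z$, $v\ne z$ and $z\subset T$. Then $T=v+z$.

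(4) $v\not\perp z$, and $T\cap Z^\perp$ contains a line $y$. The space $y+Z$ is null, so
$y\subset Z$. As $y\perp v$, it is the line $Z\cap v^\perp$. As $y\perp z$, we have $y\ne v$.
So $T=v+(Z\cap v^\perp)$.

Each $T$ occurs in at most one pair of the first two kinds, and each $v$ occurs in at most one
pair of the last two.
\end{proof}

Choose coordinates $(u,w)\in\R^2\times\R^{d+1}$ in which $Q=|u|^2-|w|^2$. All norms and
inner products below are Euclidean, and for matrices we use
$\ip{X}{Y}=\operatorname{tr}X^{\top}Y$. A null plane $T$ is the graph $\{(u,Mu)\}$ of a
matrix $M=M(T)$ with $M^{\top}M=I_2$. A null line $v$ is spanned by a vector $(u,w)$ with
$|u|=|w|=1$, and we put $L=L(v)=wu^{\top}$. If $v\subset T$ then $w=Mu$, and so
\[
|L|^2=1,\qquad |M|^2=2,\qquad \ip{L}{M}=1 .
\]
Thus $L$ and $M-L$ are orthonormal. The matrix
\[
H=H(v,T)=2sL+(1-s)M=(1+s)L+(1-s)(M-L)
\]
therefore satisfies
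\begin{equation}\label{eq:H}
|H|^2=2+2s^2,\qquad |H-M|^2=2s^2,\qquad |H-(1+s)L|^2=(1-s)^2 .
\end{equation}

\begin{lemma}\label{lem:balspheres}
For every spread measure $\nu$ there is a $g\in O(2,d+1)$ such that
$\sum_e\nu(e)H(ge)=0$.
\end{lemma}

\begin{proof}
For each $e=(v,T)$ fix a basis $a_e,b_e$ of $T$ with $a_e\in v$, and put
\[
\Phi(g)=\sum_e\nu(e)\bigl(2s\log|ga_e|+(1-s)\log|ga_e\wedge gb_e|\bigr).
\]
We claim that $\Phi(g)\to\infty$ as $g\to\infty$. Write $g=k\delta k'$, where
$k,k'\in O(2)\times O(d+1)$, and $\delta$ is diagonal in a fixed orthonormal basis, with
entries
\[
e^{h_1},\,e^{h_2},\,1,\ldots,1,\,e^{-h_2},\,e^{-h_1},\qquad h_1\ge h_2\ge0 .
\]
The first two coordinates in this basis are the $Q$-products with two vectors that span a null
plane. It suffices to consider a sequence along which $h_1\to\infty$ and $k'\to k_\infty$. Put
\[
\Theta=2sh_1+(1-s)(h_1+h_2)\ge h_1 .
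\]
The expression multiplying $\nu(e)$ is always at least $-\Theta-O(1)$. It is at least
$\Theta-O(1)$ if the first coordinate of $k_\infty a_e$ and the leading $2\times2$ minor of
$(k_\infty a_e,k_\infty b_e)$ are both nonzero. By Lemma~\ref{lem:thin}, this condition fails
only on a thin set, whose mass is at most $1/3$. Hence $\Phi\ge\Theta/3-O(1)$, which proves
the claim.

Let $g$ be a minimizer of $\Phi$. For any $(d+1)\times2$ matrix $B$, the map
$X(u,w)=(B^{\top}w,Bu)$ belongs to the Lie algebra of $O(2,d+1)$. The derivative at
$\varepsilon=0$ of the logarithm of the factor by which $e^{\varepsilon X}$ expands volume on
a subspace is $\sum_j\ip{Xf_j}{f_j}$, for any orthonormal basis $(f_j)$ of the subspace. This
equals $\ip{B}{L}$ for a null line and $\ip{B}{M}$ for a null plane. So
$\ip{B}{\sum_e\nu(e)H(ge)}=0$ for every $B$.
\end{proof}

Given $\nu$, take this $g$, and let $F$, $F_1$ and $F_2$ be $H(ge)$, $M(gT)$ and
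$(1+s)L(gv)$, each divided by $\sqrt{2+2s^2}$. By \eqref{eq:H}, $E$ can be balanced with
costs $c_1,c_2$, where
\[
\frac1{1-c_1}=1+s^2,\qquad \frac1{1-c_2}=1+\Bigl(\frac{1-s}{1+s}\Bigr)^2 .
\]
Both numbers are at most $2$, and $|E|\le mn$. Theorem~\ref{thm:spheres} now follows from
Lemma~\ref{lem:count}(b). \qed

\subsection{Proof of Lemma~\ref{lem:count}}\label{sec:lemma}

We first derive (b) from (a). Put $t=\log(2|E|)$ and $k_i=\exp((\sqrt{c_it}+A)^2)$. As long as
some class of some $\Pi_i$ has at least one but fewer than $k_i$ surviving elements, delete
them. If anything survived, then by (a) there would be at least $1.8|E|$ survivors. So
everything is deleted, and $|E|\le\sum_ik_i|\Pi_i|$. Thus $|E|\le\ell k_i|\Pi_i|$ for some
$i$, which gives (b).

\subparagraph*{The process.}
We now prove (a). The uniform measure $\nu_0$ is spread, since
$\Gamma(\nu_0)\le\ell e^{-A^2}$. For each spread $\nu$ choose maps that satisfy (i) and
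(ii).\footnote{The set of admissible tuples $(\nu,F,F_1,\ldots,F_\ell)$ is compact, so the
lexicographically first choice is a Borel function of $\nu$.}
When $\nu$ is not spread, use the maps chosen for $\nu_0$. In that case $F$ need not have mean
zero, but all the other properties hold.

Let $N$ be a large integer, put $h=\sqrt{2t/N}$, and let $Y_1,\ldots,Y_N$ be independent
standard Gaussian vectors in $\R^D$. Start from the weights $w_0=\nu_0$. Given $w_{j-1}$,
let $S_{j-1}$ be its total mass, put $\nu_{j-1}=w_{j-1}/S_{j-1}$, and let $F^j,F^j_i$ be the
maps chosen for $\nu_{j-1}$. Define
\[
w_j(e)=w_{j-1}(e)\exp\bigl(h\ip{F^j(e)}{Y_j}-h^2/2\bigr).
\]
For each $e$ the sequence $w_j(e)$ is a positive martingale. Write $\Lambda_e=|E|\,w_N(e)$.

We use two elementary facts, both proved by conditioning on one step at a time. Let $v_j$ be
bounded vectors, with $v_j$ a function of $Y_1,\ldots,Y_{j-1}$. First,
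\[
\Lambda[v]=\exp\sum_{j=1}^N\bigl(h\ip{v_j}{Y_j}-h^2|v_j|^2/2\bigr)
\]
is a probability density. Under the tilted law that it defines, $Y_j-hv_j$ is a standard
Gaussian vector, conditionally on the past. Second, if $Z_j$ is a standard Gaussian vector
conditionally on the past, and $|v_j|^2=c$ for all $j$, then $h\sum_j\ip{v_j}{Z_j}$ is normal
with mean $0$ and variance $2ct$.

Since $\Lambda_e=\Lambda[F^{\cdot}(e)]$, under the law tilted by $\Lambda_e$ the variable
$\log\Lambda_e$ is normal with mean $t$ and variance $2t$. Hence
\begin{equation}\label{eq:median}
\Ex\bigl[\Lambda_e\mathbf 1\{\Lambda_e\le e^t\}\bigr]=1/2 .
\end{equation}

\subparagraph*{The maxima stay small.}
Fix $i$ and a class $\sigma\in\Pi_i$. Put $b=c_it$ and $a=(\sqrt b+A)^2$, so that
$|\sigma|\ge e^a$. By (ii), the density $\Lambda_\sigma=\Lambda[F_i^{\cdot}(e)]$ is the same
for all $e\in\sigma$. Write $\Ex_\sigma$ for expectation under the corresponding law. For
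$e\in\sigma$, the ratio $R_e=\Lambda_e/\Lambda_\sigma$ satisfies
\[
\log R_e=h\sum_{j=1}^N\ip{F^j(e)-F^j_i(e)}{Y_j-hF^j_i(e)}-b .
\]
Under that law, $\log R_e$ is therefore normal with mean $-b$ and variance $2b$, and
$\Ex_\sigma R_e^p=e^{p(p-1)b}$. If $b>0$, take $p=\sqrt{a/b}>1$. Then
\[
\Ex\max_{e\in\sigma}\Lambda_e=\Ex_\sigma\max_{e\in\sigma}R_e
\le\Bigl(\sum_{e\in\sigma}\Ex_\sigma R_e^p\Bigr)^{1/p}
\le|\sigma|\,e^{(p-1)b-(1-1/p)a}=|\sigma|\,e^{-A^2}.
\]
If $b=0$ then $R_e=1$, and the same bound holds. Summing over all classes, we get
\[
\Ex\,\Gamma(w_N)\le\ell e^{-A^2}=\tau/20 .
\]
The function $\Gamma$ is convex, so $\Gamma(w_j)$ is a nonnegative submartingale. By Doob's
maximal inequality,
\begin{equation}\label{eq:doob}
\Pr\bigl[\Gamma(w_j)\ge0.9\,\tau\text{ for some }j\le N\bigr]\le1/18 .
\end{equation}

\subparagraph*{The total mass stays near one.}
Let $J$ be the first $j$ for which $\nu_j$ is not spread, and let $J=N$ if there is none.
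For $j\le J$ the map $F^j$ has mean zero under $\nu_{j-1}$. Since $e^x\le1+x+x^2$ for
$|x|\le1$, on the event $j\le J$ we have, for large $N$,
\[
\Ex[S_j^2\mid Y_1,\ldots,Y_{j-1}]
=S_{j-1}^2\sum_{e,e'}\nu_{j-1}(e)\nu_{j-1}(e')\,e^{h^2\ip{F^j(e)}{F^j(e')}}
\le S_{j-1}^2(1+h^4).
\]
The stopped martingale thus satisfies $\Ex(S_J-1)^2\le(1+4t^2/N^2)^N-1$, which tends to $0$
as $N\to\infty$. By Doob's inequality and \eqref{eq:doob}, for large $N$ the event
\[
\Omega=\bigl\{0.9\le S_J\le1.1\ \text{ and }\ \Gamma(w_J)<0.9\,\tau\bigr\}
\]
has probability at least $0.9$.

\subparagraph*{The conclusion.}
On $\Omega$ the measure $\nu_J$ is spread, and so $J=N$. Therefore
\begin{equation}\label{eq:mass}
\frac1{|E|}\sum_e\Ex[\Lambda_e\mathbf 1_\Omega]=\Ex[S_N\mathbf 1_\Omega]\ge0.81 .
\end{equation}
On $\Omega$ we also have $\Lambda_e\le|E|S_N\le1.1|E|$ for every $e$. If $1.1|E|\le e^t$,
then \eqref{eq:median} bounds the left side of \eqref{eq:mass} by $1/2$, a contradiction.
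Hence $|E|>e^t/1.1>0.9\,e^t$. \qed

\section{Flags in projective space}\label{sec:flags}

\subparagraph*{The setup.}
A \emph{complete flag} in projective $d$-space is a chain
$V_1\subset\cdots\subset V_d$ of subspaces of $\C^{d+1}$ with $\dim V_j=j$. We put $V_0=0$ and
$V_{d+1}=\C^{d+1}$. This instance shows, in concrete terms, how the argument works in higher
rank.

\begin{theorem}\label{thm:flags}
Let $E$ be a finite set of complete flags, and put $q=\binom{d+2}3$. Let $n_i$ be the number
of distinct chains obtained from the flags of $E$ by deleting $V_i$. Then
$|E|^{1-1/q}=O^*(\max_in_i)$, with a constant that depends on $d$.
\end{theorem}

For $d=2$ we have $q=4$, and we recover the exponent $4/3$. The exponent is tight for every
$d$, by Theorem~\ref{thm:tight}. The theorem holds over every field of characteristic zero,
since the coordinates of $E$ generate a field that embeds in $\C$.

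\subsection{Proof of Theorem~\ref{thm:flags}}

Let $\Pi_i$ group the flags that agree apart from $V_i$, and take $\tau=1/3$. Call a flag
\emph{generic} if each $V_j$ projects isomorphically onto the first $j$ coordinates.

The non-generic flags form a thin set. To see this, let the \emph{pivot} of a nonzero vector
be the position of its first nonzero coordinate. The vectors of $V_j$ have exactly $j$
pivots; let $p(j)$ be the one that does not occur in $V_{j-1}$. A flag is generic exactly when
the permutation $p$ is the identity. Otherwise $p(i)>p(i+1)$ for some $i$. In that case $p(i)$
is the larger of the two pivots of $V_{i+1}$ that do not occur in $V_{i-1}$, and a count of
dimensions gives
\[
V_i=V_{i-1}+\{x\in V_{i+1}\mid x_j=0\text{ for all }j<p(i)\}.
\]
So each class of $\Pi_i$ contains at most one flag with $p(i)>p(i+1)$.

Let $\nu$ be spread. For $g\in SL_{d+1}(\C)$ put
\[
\Phi(g)=\sum_e\nu(e)\sum_{j=1}^d\log|g\,\omega_j(e)| ,
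\]
where $\omega_j(e)$ is the wedge product of a fixed basis of the $j$-th member of $e$. Write
$g=k\delta k'$ with $k,k'$ unitary and $\delta=\operatorname{diag}(e^{h_1},\ldots,e^{h_{d+1}})$,
where the $h_j$ are nonincreasing and sum to zero. Put $\Theta=\sum_{j\le d}(h_1+\cdots+h_j)$.
Consider a sequence along which $g\to\infty$ and $k'\to k_\infty$. Then $\Theta\to\infty$. The
inner sum in $\Phi$ is always at least $-\Theta-O(1)$, and it is at least $\Theta-O(1)$ when
$k_\infty e$ is generic. Hence $\Phi\ge\Theta/3-O(1)$, and $\Phi$ attains its minimum at some
$g$.

Let $P_j$ be the orthogonal projection onto $gV_j$, and put
\[
H(e)=\sum_{j=1}^dP_j-\frac d2\,I,\qquad H_i(e)=H(e)-P_i+\frac{P_{i-1}+P_{i+1}}2 .
\]
The matrix $H(e)$ is Hermitian and has trace zero. Differentiating $\Phi(e^{\varepsilon X}g)$
for Hermitian $X$ of trace zero gives $\sum_e\nu(e)H(e)=0$. The eigenvalues of $H(e)$ are
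$\frac d2,\frac d2-1,\ldots,-\frac d2$, so $|H(e)|^2=q/2$. The matrix $H_i(e)$ does not depend
on $V_i$, and $|H(e)-H_i(e)|^2=1/2$. Thus $E$ can be balanced with all costs equal to $1/q$,
and Lemma~\ref{lem:count}(b) completes the proof. \qed

\section{Generalizations}\label{sec:general}

\subparagraph*{The general setup.}
Let $G$ be a connected noncompact simple real Lie group with trivial center. Complex simple
groups, regarded as real groups, are included. We use the standard structure theory; see
\cite{Knapp}. Let $K$ be a maximal compact subgroup, $\fg=\mathfrak k\oplus\mathfrak p$ the
Cartan decomposition, and $\fa\subset\mathfrak p$ a maximal abelian subspace, of dimension
$\ell$. The Killing form makes $\mathfrak p$ a Euclidean space and identifies $\fa$ with its
dual. Let $\alpha_1,\ldots,\alpha_\ell$ be the simple restricted roots, and put
\[
u_i=\frac{\alpha_i}{|\alpha_i|},\qquad
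\fa^+=\{\xi\in\fa\mid\ip{\xi}{u_i}\ge0\text{ for all }i\},\qquad
\rho=\frac12\sum_{\alpha>0}(\dim\fg_\alpha)\,\alpha .
\]
The \emph{cosine matrix} is $C=(\ip{u_i}{u_j})=(-\cos(\pi/m_{ij}))$, where $(m_{ij})$ is the
Coxeter matrix of the Weyl group $W$.

Let $P$ be the minimal parabolic subgroup, and let $P_i\supset P$ be the parabolic subgroup
obtained by adding the root $-\alpha_i$. The \emph{chambers} are the elements of $G/P$, and
the \emph{$i$-panels} are the fibers of the map $G/P\to G/P_i$.

\begin{theorem}\label{thm:main}
There is a constant $A$, depending only on the Coxeter matrix, such that the following hold
for every nonempty finite set $E$ of chambers.
\begin{enumerate}
\item[(a)] Let $x=(x_1,\ldots,x_\ell)$ have nonnegative entries. If, for each $i$, every
$i$-panel that meets $E$ contains at least $e^{(x_i+A)^2}$ chambers of $E$, then
\[
|E|\ge0.9\,\exp\bigl(x^{\top}C^{-1}x\bigr).
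\]
\item[(b)] Let $n_i$ be the number of $i$-panels that meet $E$. For every unit vector
$\xi\in\fa^+$ there is an $i$ such that
\[
|E|^{\,1-\ip{\xi}{u_i}^2}\le2\ell\,e^{A^2+2A\sqrt{\log(2|E|)}}\;n_i .
\]
\end{enumerate}
\end{theorem}

\subsection{Balanced position}

Let $X=G/K$ be the symmetric space, with base point $o$ and $T_oX=\mathfrak p$. We need
the following standard facts. See \cite{Eberlein} for (F1) and (F2), \cite{AB} for (F3), and
\cite[Section~3]{KLM} for (F4).

\begin{enumerate}
\item[(F1)] Every chamber can be written as $e=kP$ with $k\in K$. The isometric embedding
$\iota_e=\operatorname{Ad}(k)|_{\fa}:\fa\to\mathfrak p$ depends only on $e$. Its restriction
to $u_i^\perp$ depends only on the $i$-panel of $e$, because $K\cap P_i$ centralizes
$u_i^\perp$.

\item[(F2)] For a unit vector $\xi\in\fa^+$, let $\xi_e$ be the endpoint at infinity of the
geodesic ray from $o$ in direction $\iota_e(\xi)$. Then $g\xi_e=\xi_{ge}$ for $g\in G$, and
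every point at infinity has this form. With the Tits angle $\angle$, the boundary of $X$ is a
spherical building with these chambers. Any two chambers lie in a common apartment, which is
an isometric copy of the unit sphere of $\fa$, subdivided by the walls of $W$.

\item[(F3)] Given a chamber $c$, every panel contains a unique chamber nearest to $c$ in
gallery distance. All its other chambers are exactly one step farther from $c$.

\item[(F4)] The Busemann function $b_\eta$ of a point $\eta$ at infinity is convex and
continuously differentiable, and $-\nabla b_\eta$ is the unit vector pointing to $\eta$.
Along a unit-speed ray $\gamma$ with endpoint $\eta'$ we have
$b_\eta(\gamma(r))/r\to-\cos\angle(\eta,\eta')$.
\end{enumerate}

The Coxeter diagram is connected, so all the entries of $C^{-1}$ are positive. These entries
are the inner products between the generators of the cone $\fa^+$. Hence there is a number
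$0<\kappa\le1$, depending only on $C$, such that $\ip{\zeta}{\zeta'}\ge\kappa$ for all unit
vectors $\zeta,\zeta'\in\fa^+$. Let $\Pi_i$ be the partition of $E$ by $i$-panels, and take
$\tau=\kappa/3$.

\begin{lemma}\label{lem:balgeneral}
For every spread measure $\nu$ on $E$ and every unit vector $\xi\in\fa^+$, there is a
$g\in G$ such that $\sum_e\nu(e)\,\iota_{ge}(\xi)=0$.
\end{lemma}

\begin{proof}
Fix a chamber $c$. The chambers of $E$ that are not opposite to $c$ form a thin set. Indeed,
let $e$ be such a chamber. In an apartment containing $c$ and $e$, some chamber adjacent to
$e$ is farther from $c$ than $e$ is. By (F3), $e$ is then the unique chamber nearest to $c$ in
one of its panels.

Let $\Phi=\sum_e\nu(e)\,b_{\xi_e}$, and consider a ray with endpoint $\zeta_c$. If $e$ is
opposite to $c$, then in a common apartment the antipode of $\xi_e$ lies in $c$, and so
$-\cos\angle(\xi_e,\zeta_c)\ge\kappa$. For any other $e$ this quantity is at least $-1$.
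By (F4), the asymptotic slope of $\Phi$ along the ray is at least
\[
\kappa(1-\tau)-\tau\ge\kappa/3 .
\]
An unbounded closed convex subset of $X$ contains a ray, so the sublevel sets of $\Phi$ are
bounded. Thus $\Phi$ attains its minimum, at a point which we write as $g^{-1}o$. Then
$\sum_e\nu(e)\,b_{\xi_{ge}}$ is minimized at $o$, and its gradient there is
$-\sum_e\nu(e)\,\iota_{ge}(\xi)$.
\end{proof}

\subsection{The incidence bound}

We now prove Theorem~\ref{thm:main}. Fix a unit vector $\xi\in\fa^+$. Given a spread measure,
take $g$ from Lemma~\ref{lem:balgeneral}, and put
\[
F(e)=\iota_{ge}(\xi),\qquad F_i(e)=\iota_{ge}\bigl(\xi-\ip{\xi}{u_i}u_i\bigr).
\]
Since $g$ maps $i$-panels to $i$-panels, (F1) shows that $F_i$ is constant on the classes of
$\Pi_i$. So $E$ can be balanced with costs $c_i=\ip{\xi}{u_i}^2$, and part (b) is
Lemma~\ref{lem:count}(b).

For part (a) we may assume that $x\ne0$. Let $\eta\in\fa^+$ be the vector with
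$\ip{\eta}{u_i}=x_i$ for all $i$. Put $t=|\eta|^2=x^{\top}C^{-1}x$ and $\xi=\eta/|\eta|$.
Then $\sqrt{c_it}=x_i$, and Lemma~\ref{lem:count}(a) applies. \qed

\subsection{Tightness}\label{sec:tight}

The next construction generalizes Elekes's grid \cite{Elekes}. Its exponents are those that
govern rational points of bounded height on flag varieties \cite{FMT}.

\begin{theorem}\label{thm:tight}
Let $\xi=\rho/|\rho|$. There are arbitrarily large sets $E$ of chambers such that
$n_i=O\bigl(|E|^{1-\ip{\xi}{u_i}^2}\bigr)$ for all $i$, with a constant that depends on $G$.
\end{theorem}

\begin{proof}
Every simple real Lie algebra has a $\Q$-form whose $\Q$-rank equals its real rank; see
\cite{PR}. (For the classical, split and complex algebras the usual models have this
property.) So we may choose $\fa$, and bases of the root spaces, in such a way that the
nilpotent algebra $\mathfrak n=\bigoplus_{\alpha>0}\fg_{-\alpha}$ has rational structure
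constants. Identify $\mathfrak n$ with the group $\exp\mathfrak n$. After multiplying all the
basis vectors by a suitable integer, the Baker--Campbell--Hausdorff formula shows that their
integer span $\Lambda$ is a subgroup. The map $y\mapsto yP$ is injective on this group, so we
may regard its elements as chambers.

For $T\ge1$, let $\delta_T$ be the automorphism that multiplies $\fg_{-\alpha}$ by
$T^{\ip{\rho}{\alpha}}$. All these exponents are positive. Let $B$ be the cube of vectors with
all coordinates in $[-1,1]$, and put $E_T=\Lambda\cap\delta_TB$. Then
$|E_T|=\Theta(T^{2|\rho|^2})$. For some constant $T_0$ we have
$B\cdot B\subset\delta_{T_0}B$, and hence $E_T\cdot E_T\subset E_{T_0T}$.

Let $N_i=\exp(\fg_{-\alpha_i}\oplus\fg_{-2\alpha_i})\subset P_i$, and put
$d_i=\dim\fg_{\alpha_i}+2\dim\fg_{2\alpha_i}$. The $i$-th simple reflection maps $\rho$ to
$\rho-d_i\alpha_i$, so $d_i=2\ip{\rho}{\alpha_i}/|\alpha_i|^2$. Therefore
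\[
|E_T\cap N_i|=\Theta\bigl(T^{d_i\ip{\rho}{\alpha_i}}\bigr)
=\Theta\bigl(T^{2\ip{\rho}{u_i}^2}\bigr).
\]
A coset $yN_i$ with $y\in E_T$ lies in a single $i$-panel, and it contains at least
$|E_T\cap N_i|$ elements of $E_{T_0T}$. So $E_T$ meets
$O(T^{2|\rho|^2-2\ip{\rho}{u_i}^2})$ panels of type $i$, as claimed.
\end{proof}

\subsection{Generalized polygons and exceptional geometries}

In rank two, $\ip{\xi}{u_i}$ is the sine of the angle between $\xi$ and the $i$-th wall.
Theorems~\ref{thm:main} and~\ref{thm:tight} then take the following form.

\begin{corollary}\label{cor:polygon}
Consider the generalized $g$-gon of a simple real Lie group of rank two. For all
$\varphi,\psi\ge0$ with $\varphi+\psi=\pi/g$, the number of incidences between $m$ points and
$n$ lines is
\[
O^*\bigl(m^{\sec^2\varphi}+n^{\sec^2\psi}\bigr),
\]
with an absolute implied constant. The bound is tight, up to the subpolynomial factor, when
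its two terms are equal and $\varphi,\psi$ are the angles that $\rho$ makes with the two walls.
\end{corollary}

Here are the tight bounds in the main examples.

\begin{itemize}
\item In the real, complex, quaternionic and octonionic planes, $\rho$ bisects the cone. The
bound is $O^*(m^{4/3}+n^{4/3})$.

\item For $O(2,j+1)$ we have $2\rho=(j+1,j-1)$, in coordinates in which the walls of the null
lines and of the null planes are spanned by $(1,0)$ and $(1,1)$. This is the case $s=1/j$ of
Theorem~\ref{thm:spheres}. After applying a generic element of the group to $E_T$, all its
null lines represent spheres in $\R^j$, and its null planes represent directed points tangent
to them \cite{Cecil}. Forgetting orientations changes the counts by constant factors. The
configuration extends to $\R^d$, for $d\ge j$, by keeping the same centers and radii.

\item In the real or complex split Cayley hexagon, the points are those of a five-dimensional
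quadric. We have $\rho=\omega_1+\omega_2$ up to scale, with $|\omega_1|^2=1$,
$|\omega_2|^2=3$ and $\ip{\omega_1}{\omega_2}=3/2$. The bound is $O^*(m^{28/25}+n^{28/27})$.
\end{itemize}

In higher rank the answer is simplest for split or complex groups with one root length.
There $\ip{\xi}{u_i}^2=1/q$ for all $i$, where $\xi=\rho/|\rho|$ and $q$ is the sum of the
heights of the positive roots. So the largest number of chambers in a set that meets at most
$n$ panels is $n^{q/(q-1)+o(1)}$. We have $q=\binom{d+2}{3}$ for $A_d$, and $q=28$, $156$,
$399$ and $1240$ for $D_4$, $E_6$, $E_7$ and $E_8$.

\section{Conclusion}\label{sec:conclusion}

The bound of Theorem~\ref{thm:main} is the same for all groups with a given Weyl group.
This is why it is independent of the dimension, and it is also why it cannot be expected to be
tight, in a fixed group, for all ratios of the parameters.

The main open problem is to close this gap. Write $2\rho=\sum_iq_i\alpha_i$. Replacing $\rho$
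by another vector of $\fa^+$ in the definition of $\delta_T$ suggests that a set with at least
$k_i$ chambers in each $i$-panel that it meets should have at least
$\prod_ik_i^{q_i/d_i-o(1)}$ chambers. We have proved this only when the numbers $\log k_i$ are
proportional to $\ip{\rho}{u_i}^2$. For directed points and circles in the plane, the full
statement would give the bound $m^{1/2}n^{2/3}+m+n$, up to subpolynomial factors. When $m=n$
this is $n^{7/6}$, whereas we obtain $n^{1.172}$.

The obstacle is visible in the proof. The process must stop as soon as the measure
concentrates within the panels of any one type. In particular, it gives nothing new when each
directed point is tangent to only a bounded number of circles.

We also do not know whether the factor $e^{O(\sqrt{\log N})}$ can be removed in general.
Finally, Lemma~\ref{lem:count} makes no reference to a group. It would be interesting to find
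balanced positions for other families of curves with almost two degrees of freedom, which in
general have no symmetries.

\end{document}
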